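\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title{The category of finite dimensional modules over a W-algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\m{\mathfrak m}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\ZZ{\mathbb Z}
\newcommand\U{\mathcal U}
\newcommand\Walg{\mathcal W}
\newcommand\M{\mathcal M}
\newcommand\I{\mathcal I}
\newcommand\J{\mathcal J}
\newcommand\Orb{\mathbb O}
\newcommand\dcell{\mathbf c}
\newcommand\JCat{\mathfrak J}
\newcommand\YCat{\mathfrak Y}
\newcommand\be{\mathbf 1}
\newcommand\bE{\mathbf E}
\newcommand\bP{\mathbf P}
\newcommand\bC{\mathbf C}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\RHom{\operatorname{RHom}}
\newcommand\HC{\operatorname{HC}}
\newcommand\Fin{\operatorname{Fin}}
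\newcommand\Nil{\operatorname{Nil}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Losev and Ostrik classified the finite dimensional irreducible modules with integral central character over a finite W-algebra. We describe the whole category of finite dimensional modules, for every nilpotent orbit. For a regular central character, integral or not, it is the category of nilpotent representations of a quiver with relations of degree two, generalizing a deformed preprojective algebra. Singular central characters give corner algebras. The derived endomorphism algebra of the irreducible modules is formal, and the dimensions of all Ext groups are given by Kazhdan-Lusztig structure constants of the integral Weyl group. In the integral case we compute the Ext algebra by means of Soergel bimodules. In the classical types we deduce that it is Morita equivalent to a quotient of the W-algebra of the dual orbit in the Langlands dual Lie algebra.
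\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Finite W-algebras}
Let $\g$ be a complex semisimple Lie algebra, $\Orb\subset\g$ a nilpotent orbit, and $\Walg$ the finite W-algebra of this pair. The center of $\Walg$ is the center $Z$ of $\U:=U(\g)$. For $\Orb=\{0\}$ we have $\Walg=\U$, and by Weyl's theorem a list of the irreducible modules accounts for all finite dimensional representations.

For other orbits complete reducibility fails, so such a list is only a first step. In this paper we describe the category of finite dimensional $\Walg$-modules and compute the Ext groups between its simple objects.

\subsection{Known results}
The irreducible modules are well understood. Losev \cite{L1} proved that their orbits under the component group of $\Orb$ correspond to the primitive ideals of $\U$ with associated variety $\overline\Orb$. Losev and Ostrik \cite{LO} computed these orbits for integral central characters, by viewing the semisimple $\Walg$-modules as a module category over Lusztig's multi-fusion category of a two-sided cell. Non-integral central characters were treated by Bezrukavnikov and Losev \cite{BL}; see \cite{DF} for another approach. For dimension formulas see \cite{L3}.

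The category itself has been described in special cases. If $\Orb$ is principal in a Levi subalgebra, it can be studied through singular blocks of category $\mathcal O$, see \cite{BK,L2,We}. This covers type $A$. The subregular orbit leads to the deformed preprojective algebras of Crawley-Boevey and Holland \cite{CBH}. Petukhov \cite{Pe} related the minimal orbit to zigzag algebras. We know of no earlier description for a general orbit.

\subsection{Main theorems}\label{SS_main}
Let $\h$ be a Cartan subalgebra and $\lambda\in\h^*$ a regular dominant weight, not necessarily integral. Let $\m\subset Z$ be its maximal ideal and put $\Walg_\lambda:=\Walg/\m\Walg$. We write $\Fin^\lambda(\Walg)$ for the category of finite dimensional $\Walg$-modules killed by a power of $\m$. The completion of $Z$ at $\m$ is the completion of $S(\h)$ at $\lambda$, and we let $h\in\h$ act on these modules by $h-\lambda(h)$.

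Let $N_y$, $y\in Y$, be the simple objects of $\Fin^\lambda(\Walg)$. Set
$$N_Y:=\bigoplus_{y\in Y}N_y,\qquad E:=\Ext^\bullet_{\Walg_\lambda}(N_Y,N_Y).$$
For $\xi\in\h^*$ let $\kappa(\xi)\in E^2$ be the obstruction to deforming $N_Y$ to the central character $\lambda+\varepsilon\xi$, where $\varepsilon^2=0$. Fix dual bases $\xi_i$ of $\h^*$ and $h_i$ of $\h$.

A \emph{representation of $(E,\kappa)$} is a collection of finite dimensional $S(\h)$-modules $M_y$, $y\in Y$, together with an element
$$\alpha\in\bigoplus_{y,y'}\Ext^1_{\Walg_\lambda}(N_y,N_{y'})\otimes\Hom_{S(\h)}(M_y,M_{y'})$$
such that
\begin{equation}\label{eq:MC}
\alpha^2=\sum_i\kappa(\xi_i)\otimes h_i .
\end{equation}
These are the finite dimensional modules over a graded algebra $\Pi=\Pi(E,\kappa)$. It is the path algebra over $S(\h)$ of a quiver with vertex set $Y$ and $\dim E^1$ arrows, modulo the $\dim E^2$ components of \eqref{eq:MC}. The arrows have degree $1$ and $\h$ has degree $2$. Let $\Nil(\Pi)$ be the category of finite dimensional modules killed by all elements of large degree, and put $\bar\Pi:=\Pi/\h\Pi$.

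\begin{Thm}\label{Thm:quiver}
Let $\Orb$ be any nilpotent orbit and $\lambda$ any regular dominant weight.
\begin{enumerate}
\item There is an $\h$-linear equivalence $\Fin^\lambda(\Walg)\cong\Nil(\Pi)$. The algebra $\bar\Pi$ is finite dimensional, and finite dimensional $\Walg_\lambda$-modules correspond to finite dimensional $\bar\Pi$-modules.
\item The dg algebra $\RHom_{\Walg_\lambda}(N_Y,N_Y)$ is formal. So the derived category of complexes of $\Walg_\lambda$-modules with finite dimensional total cohomology is equivalent to the category of perfect dg modules over $E$.
\item Let $\mu$ be a dominant, possibly singular, weight with $\lambda-\mu$ integral. Let $\epsilon\in\Pi$ be the sum of the vertices $y$ such that $N_y$ survives translation to $\mu$. Then the category of finite dimensional $\Walg\otimes_ZS(\h)$-modules supported at $\mu\in\h^*$ is equivalent to $\Nil(\epsilon\Pi\epsilon)$. Finite dimensional $\Walg_\mu$-modules correspond to finite dimensional $\epsilon\bar\Pi\epsilon$-modules.
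\end{enumerate}
\end{Thm}

Every central character occurs in (3) for a suitable $\lambda$. Also, $S(\h)$ is free over $Z$, so every finite dimensional $\Walg$-module is a direct summand of one restricted from $\Walg\otimes_ZS(\h)$.

It remains to compute $E$ and $\Pi$. Let $W_\lambda$ be the integral Weyl group. The set $Y$ is a disjoint union of subsets $Y_\dcell$ indexed by two-sided cells $\dcell\subset W_\lambda$. We label the cells so that $\dcell=\{1\}$ corresponds to the principal orbit. The semisimple modules with constituents in $Y_\dcell$ form a module category $\YCat_\dcell$ over the multi-fusion category $\JCat_\dcell$ of the cell, whose simple objects we denote by $\M_z$, $z\in\dcell$.

Let $\mathcal D\subset\dcell$ be the set of distinguished involutions and $a$ the value of Lusztig's $a$-function on $\dcell$. Let $h_{x,x',z}\in\ZZ_{\geqslant0}[v^{\pm1}]$ be the structure constants of the Kazhdan-Lusztig basis in the Hecke algebra of $W_\lambda$, normalized by $h_{s,s,s}=v+v^{-1}$.

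\begin{Thm}\label{Thm:KL}
There are graded algebras $\bP_\dcell$ and $\bE_\dcell$ in $\JCat_\dcell$, depending only on the Coxeter group $W_\lambda$, its action on $\h$ and the cell $\dcell$, with the following properties.
\begin{enumerate}
\item $\Fin^\lambda(\Walg)$ is the direct sum over $\dcell$ of the categories of nilpotent $\bP_\dcell$-modules in $\YCat_\dcell$.
\item Ext groups between modules from different cells vanish. For $N,N'\in\YCat_\dcell$ we have $\Ext^i_{\Walg_\lambda}(N,N')=\Hom(N,\bE^i_\dcell\otimes N')$, compatibly with products.
\item For $y,y'\in Y_\dcell$,
\begin{equation}\label{eq:KL}
\sum_i v^{i-a}\dim\Ext^i_{\Walg_\lambda}(N_y,N_{y'})
=\sum_{d,d'\in\mathcal D}\ \sum_{z\in\dcell}h_{d,d',z}\,[\M_z\otimes N_{y'}:N_y].
\end{equation}
\end{enumerate}
\end{Thm}

So the whole category is determined by the integral Weyl group and the finite semisimple data $\YCat_\dcell$. For integral $\lambda$ there is at most one cell, and $\YCat_\dcell$ is computed in \cite{LO}. For non-integral $\lambda$ we take $\YCat_\dcell$ as an input.

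In the integral case we can write $E$ down directly. Let $B_x$, $x\in W$, be the indecomposable self-dual Soergel bimodules over $R:=S(\h^*)$. For $x,x'\in\dcell$, call a homogeneous morphism $f:B_x\to B_{x'}$ \emph{negligible} if, for every $z\in\dcell$, the morphism $\operatorname{id}_{B_z}\otimes f$ has no invertible component between shifts of summands $B_u$ with $u\in\dcell$. For a left cell $\sigma\subset\dcell$ put
$$\mathcal E_\sigma:=\End^\bullet\Big(\bigoplus_{x\in\sigma}B_x\Big)\Big/(\text{negligible morphisms}).$$
This is the algebra of the cell 2-representation, see \cite{MS,MM,MMMTZ}. Let $Q$ be the reductive centralizer of an element of $\Orb$; it acts on $\Walg$.

\begin{Thm}\label{Thm:cell}
Let $\lambda$ be integral. Let $N$ be an irreducible module lying over the primitive ideal of $\sigma$, with stabilizer $Q_N\subset Q$, and put $N_\sigma:=\bigoplus_{x\in\sigma}\M_x\otimes N$. Then
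$$\mathcal E_\sigma\cong\Ext^\bullet_{\Walg_\lambda}(N_\sigma,N_\sigma)^{Q_N}$$
as graded algebras, and $\kappa(\xi)$ is a fixed nonzero multiple of the left multiplication by $\xi$. If the Lusztig subgroup attached to this primitive ideal is trivial, then $\mathcal E_\sigma\cong E$.
\end{Thm}

For simple $\g$, an ideal with trivial Lusztig subgroup exists for every special orbit except $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$, see \cite[Section 6]{LO}.

\subsection{Discussion}
The proofs use three deep known results: Soergel's description of Harish-Chandra bimodules \cite{S1,S2}, the comparison of tensor product with truncated convolution by Bezrukavnikov, Finkelberg and Ostrik \cite{BFO}, and the Koszulity theorem of Bezrukavnikov and Mirkovi\'c \cite{BM}.

In \cite{LO} the tensor product of simple bimodules in a cell is transferred to $\Walg$. This product sees only the extreme cohomology of a convolution. Our first observation is that the remaining cohomology is the Ext algebra of the irreducible $\Walg$-modules. This gives \eqref{eq:KL} and Theorem \ref{Thm:cell}.

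An Ext algebra does not determine a category unless one controls the higher products, and $\Walg$ carries no grading that would do this. A grading appears after reduction modulo $p$ and completion. That is how we prove Theorem \ref{Thm:quiver}. Reduction of $\Walg$-modules modulo $p$ goes back to Premet, see \cite{P3}, and was applied to Grothendieck groups in \cite{Do,BL}. Relations of the form \eqref{eq:MC} occur in the deformation theory of Koszul algebras, compare \cite{BLPPW}. Theorem \ref{Thm:quiver}(2) is an algebraic counterpart of the formality of the symplectic arc algebra \cite{AS}.

\subsection{Applications}
The bimodules $B_x$ also describe projective functors for the Langlands dual Lie algebra $\g^\vee$. This leads to a duality between W-algebras. For a special orbit $\Orb$, let $\Orb^\vee\subset\g^\vee$ be the dual special orbit and $\Walg^\vee$ its W-algebra. Apply all projective endofunctors of the principal block to the finite dimensional irreducible $\Walg^\vee$-modules in this block, and let $\mathcal K\subset\Walg^\vee$ be the common annihilator of the resulting modules.

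\begin{Thm}\label{Thm:dual}
Let $\g$ be a classical simple Lie algebra, $\Orb$ a special orbit and $\lambda=\rho$. Then $\Walg^\vee/\mathcal K$ has a projective generator with endomorphism algebra $E$. So the category of $\Walg^\vee/\mathcal K$-modules is equivalent to the category of right modules over $\Ext^\bullet_{\Walg_\rho}(N_Y,N_Y)$.
\end{Thm}

In type $A$ this reflects the Koszul duality for categories $\mathcal O$, see \cite{We,BLPW}. Theorem \ref{Thm:dual} needs no torus action and applies, for example, to distinguished orbits.

We also answer a question raised in \cite[1.4]{LO}.

\begin{Cor}\label{Cor:ss}
Let $\g$ be simple, $\Orb$ special and $\lambda=\rho$. Then the quiver of $\Pi$ is connected. The subquotient $\HC_\Orb(\U_\rho)$ of the category of Harish-Chandra $\U_\rho$-bimodules is semisimple if and only if $\Orb$ is zero or principal.
\end{Cor}

\subsection{Structure of the paper}
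Sections \ref{S_HC} and \ref{S_W} state the known results that we use. In Section \ref{S_dagger} we compare Ext groups over $\U_\lambda$ and $\Walg_\lambda$. Theorem \ref{Thm:quiver} is proved in Section \ref{S_quiver}, and the remaining statements in Section \ref{S_rest}.

\subsection{Conventions and notation}
$G$ is the adjoint group of $\g$ and $W$ is the Weyl group. The trivial module has central character $\rho$. A weight is \emph{dominant} if none of its values on the positive coroots is a negative integer. We put $\U_\lambda:=\U/\m\U$. Unless we say otherwise, $\Hom$ and $\Ext$ over an algebra refer to left modules, even when the arguments are bimodules. The grading shift of Soergel bimodules is denoted by $(1)$, and their tensor product by juxtaposition. Our labeling of cells differs from the one in \cite{LO} by multiplication by the longest element.

\section{Preliminaries on Harish-Chandra bimodules and cells}\label{S_HC}

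\subsection{Subquotients}
A Harish-Chandra (HC) bimodule is a finitely generated $\U$-bimodule whose adjoint action integrates to $G$. For a finite dimensional $G$-module $V$ we have the HC bimodule $\U_V=V\otimes\U$. It is dualizable, with two-sided dual $\U_{V^*}$, and every HC bimodule is a quotient of some $\U_V$.

Let $\HC^\lambda$ be the category of HC bimodules killed by a power of $\m$ on both sides. Its objects have finite length \cite{BG}. Let $\HC_\Orb$ be the quotient of the category of HC bimodules supported on $\overline\Orb$ by those supported on $\partial\Orb$.

Two primitive ideals of $\U_\lambda$ belong to the same cell if they are the left and right annihilators of a simple object of $\HC^\lambda$. In that case they have the same associated variety. Suppose that this variety is $\overline\Orb$, and let $\J_\dcell\subset\U$ be the intersection of the ideals in the cell $\dcell$. The simple bimodules with annihilators in $\dcell$ generate a semisimple subcategory $\JCat_\dcell\subset\HC_\Orb$. It is a multi-fusion category with unit $\be=\U/\J_\dcell$, see \cite[5.3]{LO}. Every other simple bimodule in $\HC^\lambda$ killed by $\J_\dcell$ is supported on $\partial\Orb$.

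\subsection{Soergel's description}

\begin{Prop}[\cite{BG,S1,S2}]\label{Prop:Soergel}
There is a monoidal functor $B\mapsto\theta_B$ from Soergel bimodules for $W_\lambda$ over $S(\h)$ to projective endofunctors of the category of modules with generalized central character $\lambda$. It becomes an equivalence after forgetting the gradings and completing the morphism spaces. The bimodules $\theta_B(\U_\lambda)$ are the projective objects among the objects of $\HC^\lambda$ killed by $\m$ on the right, and the functor $B\mapsto\theta_B(\U_\lambda)$ is full once morphisms of all degrees are allowed.
\end{Prop}

This holds for non-integral $\lambda$ as well: modulo $\m$ the full faithfulness is the Struktursatz of \cite{S1}, which is proved for arbitrary $\lambda$.

The projective functors give pro-projective generators of $\HC^\lambda$, and the tensor product is right exact. So the category $\HC^\lambda$, with its tensor product, its pro-unit $\varprojlim\U/\m^n\U$ and the two actions of $\h$, depends only on $W_\lambda$ and its action on $\h$. In particular, it is equivalent to the analogous category for a regular integral central character of the reductive Lie algebra $\g_\lambda$ whose Cartan subalgebra is $\h$ and whose roots are the integral roots of $\lambda$. We use this equivalence to transport the labels $\dcell$ and $\M_z$, defined next, from $\g_\lambda$ to $\g$.

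\subsection{Convolution and derived tensor products}
In this subsection $\lambda$ is integral and $\g$ may be reductive. Let $\mathcal B$ be the flag variety. Soergel bimodules over $R=S(\h^*)$ are identified with semisimple complexes in $D^b_G(\mathcal B\times\mathcal B)$, the tensor product being the convolution, see \cite[Section 3]{BY}. View these complexes as complexes of bimodules over the sheaf of $\lambda$-twisted differential operators and take derived global sections. By \cite{BB} we get a monoidal functor
$$K:\{\text{Soergel bimodules}\}\to D^b(\U_\lambda\otimes\U_\lambda^{opp}),\qquad K(B(1))=K(B)[1].$$
The complexes $K(B)$ have HC cohomology. The degree $2$ endomorphism $\xi\in\h^*$ of $R$ acts on complexes of D-modules as the corresponding class in $H^2(\mathcal B)$.

The complex $K(B_x)$ is obtained from a simple HC bimodule by the long intertwining functor \cite{BeGi}. By \cite{BFO}, this functor is exact up to a shift on each cell subquotient. In our notation the result reads as follows.

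\begin{Prop}[\cite{BFO}]\label{Prop:BFO}
Let $\dcell\subset W$ be a two-sided cell and $\Orb$ its special orbit, which has codimension $2a$ in the nilpotent cone.
\begin{enumerate}
\item For $x\in\dcell$, the cohomology of $K(B_x)$ is supported on $\overline\Orb$. In $\HC_\Orb$ it vanishes outside degree $a$, and the objects $\M_x:=H^aK(B_x)$ are the distinct simple objects of $\JCat_\dcell$.
\item If $u\notin\dcell$ and $B_u$ occurs in $B_zB_x$ with $x,z\in\dcell$, then the cohomology of $K(B_u)$ is supported on $\partial\Orb$.
\item The map $t_x\mapsto[\M_x]$ identifies Lusztig's asymptotic ring of $\dcell$ with $K_0(\JCat_\dcell)$.
\end{enumerate}
\end{Prop}

By (3), $\be=\bigoplus_{d\in\mathcal D}\M_d$. Moreover, the $\M_x$ with $x$ in a left cell $\sigma$ are the simple objects with a given right annihilator, which we call the primitive ideal of $\sigma$.

Let $B$ be a sum of shifts of the bimodules appearing in (1) and (2). Then in $\HC_\Orb$
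\begin{equation}\label{eq:cohom}
H^iK(B)=\bigoplus_{u\in\dcell}\big(\text{multiplicity space of }B_u(a-i)\text{ in }B\big)\otimes\M_u .
\end{equation}
A morphism acts on the left hand side through its action on the multiplicity spaces. Indeed, a component between non-isomorphic summands either connects different cohomological degrees or connects non-isomorphic simple objects.

\section{Preliminaries on W-algebras}\label{S_W}

\subsection{The functor $\bullet_\dagger$}
The algebra $\Walg$ is Noetherian and is flat over $Z$, see \cite{P2}. We use the following results of Losev, collected in \cite[4.3]{LO}.

\begin{Prop}[\cite{L1}]\label{Prop:dagger}
There is an exact $Z$-bilinear tensor functor $\bullet_\dagger$ from HC bimodules to $Q$-equivariant $\Walg$-bimodules, with $\U_\dagger=\Walg$. It identifies $\HC_\Orb$ with a full subcategory of the category of finite dimensional equivariant bimodules, closed under subquotients. If $\J$ is primitive with associated variety $\overline\Orb$, then $\J_\dagger$ is the annihilator of one $Q$-orbit of finite dimensional irreducible modules, and each orbit arises from a unique $\J$.
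\end{Prop}

Let $Y_\dcell\subset Y$ be the set of modules lying over the ideals in $\dcell$. Then
$$\be_\dagger=\bigoplus_{y\in Y_\dcell}\End_\C(N_y).$$
The category $\JCat_\dcell$ acts on $\YCat_\dcell$ by $\M\otimes N:=\M_\dagger\otimes_\Walg N$. Since $Q$ is reductive, equivariant bimodules over $\be_\dagger$ are semisimple. Hence a HC bimodule killed by $\J_\dcell$ on both sides defines an object of $\JCat_\dcell$.

\subsection{Irreducible modules}
Let $\lambda$ be integral. Call a primitive ideal \emph{free} if its Lusztig subgroup is trivial.

\begin{Prop}[\cite{LO}]\label{Prop:LO}
The module category $\YCat_\dcell$ is indecomposable. If the ideal of $\sigma$ is free and $N$ lies over it, then the modules $\M_x\otimes N$, $x\in\sigma$, are precisely the $N_y$, $y\in Y$, without repetitions.
\end{Prop}

The first claim is \cite[Theorem 5.1]{LO}. The second follows from \cite[Theorem 1.1 and 7.2]{LO}: the category $\JCat_\dcell$ consists of the endofunctors of $\YCat_\dcell$ that commute with Lusztig's quotient, and the orbit of $N$ under this group is free.

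\subsection{Positive characteristic}\label{SS_p}
Let $p$ be a sufficiently large prime, the bound depending only on $\g$, and put $\F=\overline\F_p$. The algebra $\Walg$ has a form over a finite localization of $\ZZ$, and hence a reduction $\Walg_\F$. Its $p$-center is the algebra of functions on the Frobenius twist of the Slodowy slice $S$. Let $\chi\in S$ be the base point.

The restriction of $U(\g_\F)$ to this slice is a matrix algebra of size $p^{\dim\Orb/2}$ over $\Walg_\F$, compatibly with the centers, see \cite{P3,GT}. Combining this with \cite{BMR} and \cite[Theorem 1.5.1, Sections 1.6, 5.5 and 6]{BM}, one gets the following statement.

\begin{Prop}[\cite{BMR,BM}]\label{Prop:BM}
Let $\lambda\in\h^*_{\F_p}$ be regular. There is a graded algebra $\widetilde A=\bigoplus_{i\geqslant0}\widetilde A_i$ with the following properties.
\begin{enumerate}
\item $\widetilde A_0$ is a finite product of copies of $\F$, and $\widetilde A$ is free over a central subalgebra $S(\h_\F)$, where $\h_\F$ has degree $2$.
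\item $A:=\widetilde A/\h_\F\widetilde A$ is Koszul.
\item The completion of $\widetilde A$ is Morita equivalent to the completion of $\Walg_\F$ at the central character $(\chi,\lambda)$. An element $h\in\h_{\F_p}\subset\widetilde A$ corresponds to $\bar h-\bar h^{\,p}$, where $\bar h=h-\lambda(h)$ lies in the completed Harish-Chandra center.
\end{enumerate}
\end{Prop}

Here $\widetilde A$ is the basic endomorphism algebra of the tilting bundle on the preimage of $S$ in the Grothendieck resolution, and $A$ is the analogous algebra for the Springer resolution.

\section{The functor $\bullet_\dagger$ and Ext groups}\label{S_dagger}

\subsection{Obstruction classes}
Let $\Walg_{\lambda+\varepsilon\xi}$ be the base change of $\Walg$ along the homomorphism $Z\to\C[\varepsilon]/(\varepsilon^2)$ given by $\lambda+\varepsilon\xi$. Take a projective resolution $(P,\partial)$ of a $\Walg_\lambda$-module $M$. Lift its terms to projective $\Walg_{\lambda+\varepsilon\xi}$-modules and lift $\partial$ to a map $\tilde\partial$. Then $\tilde\partial^2$ is $\varepsilon$ times a cocycle, whose class is $\kappa(\xi)\in\Ext^2_{\Walg_\lambda}(M,M)$.

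This definition applies to any flat family of algebras. The class is natural in $M$ and is compatible with Morita equivalences and with base change.

\subsection{Comparison of Ext groups}

\begin{Prop}\label{Prop:Ext}
Let $\M,\M'$ be HC $\U_\lambda$-bimodules. Then $\Ext^i_{\U_\lambda}(\M,\M')$ is a HC bimodule, and there are natural isomorphisms of equivariant bimodules
$$\Ext^i_{\U_\lambda}(\M,\M')_\dagger\cong\Ext^i_{\Walg_\lambda}(\M_\dagger,\M'_\dagger).$$
They respect Yoneda products and the classes $\kappa(\xi)$. Moreover, $\M_\dagger$ has a finite resolution by finitely generated projective left $\Walg_\lambda$-modules.
\end{Prop}

Here an invariant central element of a bimodule, such as $\kappa(\xi)$, is viewed as a morphism from $\U_\lambda$, so that $\bullet_\dagger$ applies to it.

\begin{proof}
Resolve $\M$ by bimodules of the form $\U_\lambda\otimes_\U\U_V$. They are free on the left. Since $\U_\lambda$ has finite global dimension \cite{BB}, some syzygy is projective on the left. By the reductivity of $G$, it is a direct summand of a bimodule of the same form. So we get a finite resolution $P$ by such summands.

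The bimodule $\Hom_\U(\U_V,\M')=\U_{V^*}\otimes_\U\M'$ is HC. Hence so are the Ext groups. A tensor functor preserves duals, so $(\U_V)_\dagger$ is a finitely generated projective left $\Walg$-module, with dual $(\U_{V^*})_\dagger$. Therefore $P_\dagger$ is a projective resolution of $\M_\dagger$ over $\Walg_\lambda$, and the canonical map
$$\Hom_\U(P,X)_\dagger\to\Hom_\Walg(P_\dagger,X_\dagger)$$
is bijective for every HC bimodule $X$ with $\m X=0$. This map is adjoint to the image of the evaluation morphism under $\bullet_\dagger$, so it respects compositions. Apply it to the terms of a similar resolution of $\M'$ and take cohomology. This gives the isomorphisms and their compatibility with products.

Finally, the terms and the differential of $P$ lift $G$-equivariantly to $\U_{\lambda+\varepsilon\xi}$, that is, they lift as HC bimodules. Applying $\bullet_\dagger$ to such a lift gives a lift of $P_\dagger$. So the obstruction classes correspond to each other.
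\end{proof}

In particular, $\Ext^i_{\U_\lambda}(\M,\M')$ is killed by $\bullet_\dagger$ if one of its arguments is. So the Ext bifunctors and their products descend to $\U_\lambda$-bimodules viewed in $\HC_\Orb$.

\section{Proof of Theorem \ref{Thm:quiver}}\label{S_quiver}

\subsection{Deformations of Koszul algebras}

\begin{Lem}\label{Lem:Koszul}
Let $\widetilde A$ satisfy (1) and (2) of Proposition \ref{Prop:BM}. Let $Y$ be a set of simple $\widetilde A_0$-modules, $L$ their direct sum, and $E_Y:=\Ext^\bullet_A(L,L)$. Then $\RHom_A(L,L)$ is formal. The quotient of $\widetilde A$ by the idempotents outside $Y$ is isomorphic to $\Pi(E_Y,\kappa)$ as a graded $S(\h_\F)$-algebra.
\end{Lem}

\begin{proof}
The endomorphism algebra of the minimal graded resolution of $L$ is bigraded. By Koszulity its cohomology lies on the diagonal. Truncating it along the diagonal gives a dg subalgebra that maps quasi-isomorphically both to the whole algebra and to its cohomology. This proves formality.

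Write $A=T(V)/(\mathcal R)$, where $V=A_1=\widetilde A_1$, the tensor algebra is taken over $A_0$, and $\mathcal R\subset V\otimes_{A_0}V$. Multiplication in $\widetilde A$ restricts to a map $c:\mathcal R\to\h_\F\otimes A_0$. We get a homomorphism
$$\big(S(\h_\F)\otimes T(V)\big)\big/\big(r-c(r):r\in\mathcal R\big)\to\widetilde A,$$
which is bijective modulo $\h_\F$. Since $\widetilde A$ is free over $S(\h_\F)$, it is bijective by the graded Nakayama lemma.

The Koszul resolution identifies the first two Ext groups of $A_0$ with $V^*$ and $\mathcal R^*$. Up to an overall sign, the Yoneda product is dual to the inclusion $\mathcal R\subset V\otimes_{A_0}V$. Lift the first two differentials to $\widetilde A$ by the same formulas. Their composition is $c$, so $\kappa$ is dual to $c$.

Thus the relations $r=c(r)$ are the components of \eqref{eq:MC}, up to a sign that is removed by multiplying all arrows by $\sqrt{-1}$. This proves the lemma when $Y$ contains all simple modules. In general, setting $M_y=0$ for $y\notin Y$ in \eqref{eq:MC} gives the equation for $(E_Y,\kappa)$.
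\end{proof}

\subsection{Reduction modulo $p$}
Let $\I\subset\Walg$ be the annihilator of $N_Y$. Let $\epsilon_y\in\Pi$ be the vertex idempotents. The algebra
$$\Pi':=\bigoplus_{y,y'}\Hom_\C(N_y,N_{y'})\otimes\epsilon_{y'}\Pi\epsilon_y$$
is Morita equivalent to $\Pi$. Let $\mathfrak r\subset\Pi'$ be its ideal of elements of positive degree.

Each $N_y$ is a direct summand of $\be_\dagger$ for some cell. So, by Proposition \ref{Prop:Ext}, $N_Y$ has a finite resolution $P$ by finitely generated projective $\Walg_\lambda$-modules. Choose a finitely generated subring $\Lambda\subset\C$ with the following properties.
\begin{itemize}
\item[(a)] $\Walg$, $Z$ and $\lambda$ are defined over $\Lambda$. The values of $\lambda$ on the coroots are invertible in $\Lambda$. So are the primes excluded in Subsection \ref{SS_p} and the primes not exceeding $\dim N_Y$.
\item[(b)] Each $N_y$ has a $\Lambda$-free form, and $\Walg_\Lambda\to\bigoplus_y\End_\Lambda(N_{y,\Lambda})$ is surjective. Let $\I_\Lambda$ be the kernel.
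\item[(c)] $P$ comes from a projective resolution $P_\Lambda$ of $N_{Y,\Lambda}$, and the lifts defining $\kappa$ exist over $\Lambda$.
\item[(d)] The cohomology $E_\Lambda$ of $\End(P_\Lambda)$ is free over $\Lambda$.
\end{itemize}
Each property is achieved by adjoining and inverting finitely many elements. For (c) we use that the homology of a form of $P\to N_Y$ is finitely generated over $\Walg_\Lambda$ and is $\Lambda$-torsion. For (d) we use that $E_\Lambda$ is finitely generated over $\Lambda$. The pair $(E_\Lambda,\kappa)$ defines forms of $\Pi$ and $\Pi'$ over $\Lambda$.

Take any homomorphism $\Lambda\to\F_p$ and denote base change to $\F=\overline\F_p$ by a subscript. The weight $\lambda$ remains regular. The $N_{y,\F}$ are irreducible and pairwise non-isomorphic, and their Ext algebra is $E_\F$.

\begin{Lem}\label{Lem:modp}
The dg algebra $\End(P_\F)$ is formal. There are algebra isomorphisms
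\begin{equation}\label{eq:modp}
\Walg_\F/\I_\F^n\cong\Pi'_\F/\mathfrak r_\F^n,\qquad n\geqslant1,
\end{equation}
compatible with each other and $\h$-linear for $n\leqslant p$.
\end{Lem}

\begin{proof}
Let $\eta\in S$ be the $p$-character of $N_{y,\F}$. It is nilpotent because $\lambda$ is defined over $\F_p$. The corresponding $\g_\F$-module has dimension $p^{\dim\Orb/2}\dim N_y$. By Premet's theorem \cite{P1}, this number is divisible by $p^{\dim G\eta/2}$. Since $p>\dim N_y$, we get $\dim G\eta\leqslant\dim\Orb$. Every nilpotent point of $S$ other than $\chi$ has a larger orbit, so $\eta=\chi$.

Thus the $N_{y,\F}$ are modules over the completion in Proposition \ref{Prop:BM}(3), and they correspond to a set of simple $\widetilde A_0$-modules. Central completion and Morita equivalence do not change their derived endomorphism algebra. They do not change $\kappa$ either, because $\bar h-\bar h^{\,p}$ agrees with $\bar h$ to first order. So Lemma \ref{Lem:Koszul} gives the formality. It also identifies $\Pi_\F$ with the quotient of $\widetilde A$ by the idempotents outside $Y$.

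The completion of $\Walg_\F$ is recovered from its basic algebra and the dimensions of its simple modules. The ideal $\I_\F$ corresponds to the ideal generated by $\widetilde A_{>0}$ and the idempotents outside $Y$. Dividing by its $n$-th power gives \eqref{eq:modp}. For $n\leqslant p$ the element $\bar h^{\,p}$ vanishes modulo $\I_\F^n$, whence the $\h$-linearity.
\end{proof}

\subsection{Return to characteristic zero}
Let $X$ be the countable set of all homomorphisms from $\Lambda$ to the fields $\F_p$. For a nonzero $r\in\Lambda$, let $X_r\subset X$ consist of those that do not kill $r$. The ring $\Lambda[r^{-1}]$ maps to a number field, and infinitely many primes split completely in that field. So $X_r$ is infinite. Since $X_r\cap X_{r'}=X_{rr'}$, there is an ultrafilter on $X$ containing all $X_r$.

The ultraproduct of the fields $\F$ is algebraically closed of characteristic $0$, has the cardinality of the continuum, and contains $\Lambda$. Identify it with $\C$ over $\Lambda$. Ultraproducts are exact. For a finitely generated $\Lambda$-module $M$, the ultraproduct of the spaces $M_\F$ is $M\otimes_\Lambda\C$.

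\begin{proof}[Proof of (1)]
Both $\Walg_\Lambda/\I_\Lambda^n$ and $\Pi'_\Lambda/\mathfrak r_\Lambda^n$ are finitely generated over $\Lambda$. So the ultraproducts of \eqref{eq:modp} are compatible isomorphisms $\Walg/\I^n\cong\Pi'/\mathfrak r^n$. They are $\h$-linear because, for fixed $n$, the condition $p\geqslant n$ holds on a set from the ultrafilter. A finite dimensional module lies in $\Fin^\lambda(\Walg)$ exactly when it is killed by a power of $\I$. This gives the equivalence.

Let $\J$ be the intersection of the primitive ideals with central character $\lambda$ and associated variety $\overline\Orb$, so that $\J_\dagger=\I$. The bimodule $\U_\lambda$ has finite length, so the images of the powers of $\J$ in $\U_\lambda$ stabilize. By Proposition \ref{Prop:dagger}, the same holds for the powers of $\I$ in $\Walg_\lambda$. Hence the powers of the positive degree ideal of $\bar\Pi$ stabilize, and $\bar\Pi$ is finite dimensional.
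\end{proof}

\begin{proof}[Proof of (2)]
For each point of $X$, Lemma \ref{Lem:modp} and a cofibrant replacement give quasi-isomorphisms of dg algebras
$$\End(P_\F)\leftarrow C_\F\to E_\F .$$
Their ultraproducts are again quasi-isomorphisms. So the ultraproduct $D$ of the dg algebras $\End(P_\F)$ is formal, with cohomology $E$. The natural homomorphism $\End(P)=\End(P_\Lambda)\otimes_\Lambda\C\to D$ is a quasi-isomorphism by (d). Hence $\End(P)$ is formal. The second claim follows because $N_Y$ generates the derived category in question.
\end{proof}

\subsection{Singular central characters}

\begin{proof}[Proof of (3)]
Translation from $\lambda$ to $\mu$ lifts to an exact $\h$-linear functor $T$ from $\U$-modules with generalized central character $\lambda$ to $\U\otimes_ZS(\h)$-modules supported at $\mu$. By the localization theorem, $T$ has a fully faithful left adjoint, see \cite{BB,BeGi}. Both functors send a module $M$ to a subquotient of $V\otimes M$, for a finite dimensional $\g$-module $V$.

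Skryabin's equivalence identifies finite dimensional $\Walg$-modules with a Serre subcategory of $\U$-modules. This subcategory is stable under $V\otimes\bullet$, by \cite[5.6, 5.7]{LO}. So both functors restrict to finite dimensional modules over the W-algebras.

Therefore the category in (3) is the quotient of $\Fin^\lambda(\Walg)$ by the kernel of $T$. Under (1), this kernel consists of the modules killed by $\epsilon$. Since $\Pi$ is finite over $S(\h)$, the quotient is $\Nil(\epsilon\Pi\epsilon)$. The $\Walg_\mu$-modules are those on which $\h$ acts by zero.
\end{proof}

\section{Proofs of the remaining results}\label{S_rest}

\subsection{Proof of Theorem \ref{Thm:KL}}
Put $\mathcal F^n:=\sum_{i+2j\geqslant n}\J_\dcell^i\m^j\subset\U$ and define
$$\bP_\dcell:=\bigoplus_{n\geqslant0}\mathcal F^n/\mathcal F^{n+1},\qquad
\bE_\dcell:=\Ext^\bullet_{\U_\lambda}(\U/\J_\dcell,\U/\J_\dcell).$$
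All graded components are killed by $\J_\dcell$ on both sides. So these are graded algebras in $\JCat_\dcell$.

Both are defined in terms of the monoidal category $\HC^\lambda$ and its $\h$-actions. Indeed, $\J_\dcell$ gives the largest subobject of the pro-unit that kills the simple objects of the cell, and this determines $\bP_\dcell$. To obtain $\bE_\dcell$, take a projective resolution of $\U/\J_\dcell$ among the objects killed by $\m$ on the left, and pass to the cohomology of its internal endomorphism algebra. By Proposition \ref{Prop:Soergel}, the two algebras depend only on $(W_\lambda,\h,\dcell)$.

\smallskip
\emph{Proof of (2).} Let $\dcell'\neq\dcell$ be another cell with orbit $\Orb$. The bimodules $\Ext^i_{\U_\lambda}(\U/\J_\dcell,\U/\J_{\dcell'})$ are killed by $\J_\dcell$ on the left and by $\J_{\dcell'}$ on the right. So they vanish in $\HC_\Orb$, and Proposition \ref{Prop:Ext} gives the first claim. The same proposition gives
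$$(\bE_\dcell)_\dagger=\Ext^\bullet_{\Walg_\lambda}(\be_\dagger,\be_\dagger)
=\bigoplus_{y,y'\in Y_\dcell}\Ext^\bullet_{\Walg_\lambda}(N_y,N_{y'})\otimes N_y\otimes N_{y'}^*,$$
compatibly with products. This is the second claim.

\smallskip
\emph{Proof of (1).} By (2), $\Pi'$ is a product of algebras $\Pi'_\dcell$. Each factor is generated by its degree $0$ and degree $1$ parts together with $\h$. So in $\Pi'_\dcell$ the ideal $\sum_{i+2j\geqslant n}\mathfrak r^i\h^j$ is the part of degree at least $n$. The isomorphisms $\Walg/\I^n\cong\Pi'/\mathfrak r^n$ and Proposition \ref{Prop:dagger} now give $(\bP_\dcell)_\dagger\cong\Pi'_\dcell$.

A $\bP_\dcell$-module in $\YCat_\dcell$ is, by definition, a finite dimensional $(\bP_\dcell)_\dagger$-module. So (1) follows from Theorem \ref{Thm:quiver}(1).

\smallskip
\emph{Proof of (3).} By (2), it suffices to prove that
\begin{equation}\label{eq:class}
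\sum_iv^{i-a}[\bE^i_\dcell]=\sum_{d,d'\in\mathcal D}\ \sum_{z\in\dcell}h_{d,d',z}[\M_z].
\end{equation}
Both sides depend only on $(W_\lambda,\h,\dcell)$. So we may replace $\g$ with $\g_\lambda$ and assume that $\lambda$ is integral. The center of $\g_\lambda$ acts by scalars and plays no role.

The bimodule $B_{x^{-1}}$ is a two-sided dual of $B_x$, and $K$ is monoidal. Hence
\begin{equation}\label{eq:RHom}
\RHom_{\U_\lambda}(K(B_x),K(B_{x'}))\cong K(B_{x^{-1}}B_{x'}).
\end{equation}
For $x\in\dcell$, the cones of the truncation morphisms
$$K(B_x)\leftarrow\tau_{\leqslant a}K(B_x)\to\M_x[-a]$$
have cohomology supported on $\partial\Orb$. By Proposition \ref{Prop:Ext}, these morphisms induce isomorphisms on Ext groups in $\HC_\Orb$. So for $x,x'\in\dcell$ we have, in $\HC_\Orb$ and compatibly with products,
\begin{equation}\label{eq:ExtK}
\Ext^i_{\U_\lambda}(\M_x,\M_{x'})\cong H^iK(B_{x^{-1}}B_{x'}).
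\end{equation}
Sum over $x,x'\in\mathcal D$ and apply \eqref{eq:cohom}. The polynomials $h_{d,d',z}$ are invariant under $v\mapsto v^{-1}$, so we obtain \eqref{eq:class}. \qed

\subsection{Proof of Theorem \ref{Thm:cell}}
Let $x,x'\in\dcell$ and put $X^i:=\Ext^i_{\U_\lambda}(\M_x,\M_{x'})\in\JCat_\dcell$. A morphism $f:B_x\to B_{x'}(i)$ corresponds by adjunction to a morphism
$$f':R\to B_{x^{-1}}B_{x'}(i).$$
By \eqref{eq:ExtK}, $H^0K(f')$ is a map $\U_\lambda\to X^i$. It factors through a morphism $\bar f:\be\to X^i$ in $\JCat_\dcell$.

Under \eqref{eq:RHom}, the image of $1\in\U_\lambda$ is $K(f)$, viewed as a morphism of complexes of left modules. So $f\mapsto\bar f$ takes compositions to Yoneda products.

\begin{Lem}\label{Lem:cell}
The map $f\mapsto\bar f$ is onto $\Hom_{\JCat_\dcell}(\be,X^i)$. Its kernel consists of the negligible morphisms.
\end{Lem}

\begin{proof}
Put $\bC:=\bigoplus_{d\in\mathcal D}B_d$ and apply the construction to the identity of $\bC$. We get the unit $\be\to\bE^0_\dcell$. It is an isomorphism, because $(\bE^0_\dcell)_\dagger=\End_\Walg(\be_\dagger)$. By \eqref{eq:cohom}, the summands of $\bC\bC$ that contribute to $H^0$ therefore add up to $\bC(a)$. Composing $R\to\bC\bC$ with the projection to these summands, we get a morphism
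$$\iota:R\to\bC(a)$$
that induces an isomorphism $\be\to H^0K(\bC(a))$.

By \eqref{eq:cohom} again, every morphism $H^0K(\bC(a))\to X^i$ is induced by a morphism $g:\bC(a)\to B_{x^{-1}}B_{x'}(i)$. Taking $f'=g\circ\iota$ proves the surjectivity.

By \eqref{eq:cohom}, $f$ is negligible if and only if $K(\operatorname{id}_{B_z}\otimes f)$ vanishes on cohomology in $\HC_\Orb$ for all $z\in\dcell$. The morphism $f'$ factors through $\operatorname{id}_{B_{x^{-1}}}\otimes f$. So $\bar f=0$ for negligible $f$.

Conversely, by \eqref{eq:ExtK}, the map induced on cohomology by $\operatorname{id}_{B_z}\otimes f$ is the Yoneda multiplication by $\bar f$,
$$\Ext^\bullet_{\U_\lambda}(\M_{z^{-1}},\M_x)\to\Ext^{\bullet+i}_{\U_\lambda}(\M_{z^{-1}},\M_{x'}).$$
It vanishes if $\bar f=0$.
\end{proof}

Now let $x,x'\in\sigma$. By Propositions \ref{Prop:dagger} and \ref{Prop:Ext}, $\Hom_{\JCat_\dcell}(\be,X^i)$ is the space of $Q$-invariant classes in $\Ext^i_{\Walg_\lambda}(\M_{x\dagger},\M_{x'\dagger})$ that commute with the right action of $\Walg$. This action factors through $\bigoplus_{N'}\End_\C(N')$, where $N'$ runs over the $Q$-orbit of $N$. Hence
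\begin{align*}
\Hom_{\JCat_\dcell}(\be,X^i)
&=\Big(\bigoplus_{N'}\Ext^i_{\Walg_\lambda}(\M_x\otimes N',\M_{x'}\otimes N')\Big)^Q\\
&=\Ext^i_{\Walg_\lambda}(\M_x\otimes N,\M_{x'}\otimes N)^{Q_N}.
\end{align*}
Together with Lemma \ref{Lem:cell}, this gives the isomorphism of the theorem.

Let $f$ be the left multiplication by $\xi\in\h^*$ on $B_x$. As a morphism of complexes of left modules, $K(f)$ is the action of $\xi\in H^2(\mathcal B)$. Up to a fixed nonzero scalar, this class in $H^2(\mathcal B)$ is the class of the deformation of the sheaf of twisted differential operators from $\lambda$ to $\lambda+\varepsilon\xi$. So $K(f)$ is that multiple of $\kappa(\xi)$. By Proposition \ref{Prop:Ext}, the same holds over $\Walg_\lambda$.

Finally, suppose that the ideal of $\sigma$ is free, and let $d\in\sigma$ be the distinguished involution. By Proposition \ref{Prop:LO}, we have $N_\sigma=N_Y$, and
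$$\Hom_{\JCat_\dcell}(\be,X^i)=\Hom_{\JCat_\dcell}(\M_d,X^i)\cong\Hom_\Walg(N,X^i\otimes N).$$
The last space is all of $\Ext^i_{\Walg_\lambda}(\M_x\otimes N,\M_{x'}\otimes N)$. So $\mathcal E_\sigma\cong E$. \qed

\subsection{Proof of Theorem \ref{Thm:dual}}
The Cartan subalgebra of $\g^\vee$ is $\h^*$. So Proposition \ref{Prop:Soergel} for $\g^\vee$ involves the same Soergel bimodules over $R$. Write $\U^\vee=U(\g^\vee)$, let $\U^\vee_\rho$ be its quotient with trivial central character, and let $\theta_x$ be the projective functor of $B_x$. Let $L_x$ be the simple quotient of $\theta_x(\U^\vee_\rho)$.

The $L_x$ with $x\in\dcell$ are the simple bimodules with associated variety $\overline{\Orb^\vee}$. Those with $x$ in a left cell $\sigma$ are the ones with a given right annihilator $\J^\vee$. Let $\mathcal C\subset\HC_{\Orb^\vee}$ consist of the bimodules in the principal block that are killed by $\J^\vee$ on the right. Its simple objects are the $L_x$, $x\in\sigma$, and their projective covers are $P_x:=\theta_x(\U^\vee/\J^\vee)$.

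\smallskip
\emph{Step 1.} We claim that $\End(\bigoplus_{x\in\sigma}P_x)=\mathcal E_\sigma$. This is known, see \cite{MS,MM}; we include the argument. By Proposition \ref{Prop:Soergel} and projectivity, every morphism $P_x\to P_{x'}$ comes from a morphism $f:B_x\to B_{x'}$, not necessarily homogeneous.

For $z\in\dcell$, the functor $\theta_z$ sends every object of $\mathcal C$ to a projective one. By exactness it suffices to check this for $L_x$. If $\J'$ is the left annihilator of $L_x$, then $\theta_zL_x=\theta_z(\U^\vee/\J')\otimes L_x$. The first factor is projective in the analog of $\mathcal C$ for $\J'$. The functor $\bullet\otimes L_x$ has the exact right adjoint $\bullet\otimes L_x^*$, so it preserves projectives.

Suppose that $f$ induces a morphism with nonzero image. Some $\theta_z$ with $z\in\dcell$ does not kill this image. Then $\theta_z(f)$ has a nonzero projective image and a projective cokernel. So it has an invertible component between summands $P_u$, $u\in\sigma$.

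The summands $B_u$ of $B_zB_x$ with $u\in\dcell$ satisfy $u\in\sigma$, and the other summands kill $\U^\vee/\J^\vee$. Hence some homogeneous component of $f$ is not negligible. Conversely, if $f$ induces zero, then so does every $\theta_z(f)$, and all homogeneous components of $f$ are negligible. This proves the claim.

\smallskip
\emph{Step 2.} Suppose that $\J^\vee$ is free, and let $N^\vee$ be an irreducible $\Walg^\vee$-module over it. The functor $\Phi(\M):=\M_\dagger\otimes_{\Walg^\vee}N^\vee$ on $\mathcal C$ is exact and faithful. By Proposition \ref{Prop:LO}, it is bijective on the simple objects of the block.

The functor $\Phi$ also commutes with passing to the maximal semisimple quotient. Indeed, in $\mathcal C$ this quotient is obtained by tensoring on the left with the unit $\be$ of the cell, and for modules it is obtained by tensoring with $\be_\dagger$. So $\Phi(P_x)$ has simple top $\Phi(L_x)$.

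Put $P:=\bigoplus_{x\in\sigma}P_x$. Then
$$[P:L_x]=\dim\Hom(P_x,P)\leqslant\dim\Hom(\Phi P_x,\Phi P)\leqslant[\Phi P:\Phi L_x]=[P:L_x].$$
So equalities hold throughout, and $\End(\Phi P)=\mathcal E_\sigma$.

The annihilator of $\Phi P$ is $\mathcal K$. Indeed, $\Phi P_x=\theta_xN^\vee$, and every translate $\theta\Phi(L_x)=\Phi(\theta L_x)$ is a quotient of a power of $\Phi P$. Let $\widetilde P_x$ be the projective cover of $\Phi L_x$ over $\Walg^\vee/\mathcal K$. It surjects onto $\Phi P_x$, and it embeds into a power of the faithful module $\Phi P$. By the equalities above, every map $\widetilde P_x\to\Phi P$ factors through $\Phi P_x$. Hence $\widetilde P_x=\Phi P_x$, and $\Phi P$ is a projective generator.

\smallskip
\emph{Step 3.} By Theorem \ref{Thm:cell} and Step 2, it remains to find $\sigma$ for which both its ideal $\J\subset\U$ and the ideal $\J^\vee\subset\U^\vee$ are free. This is the only place where we use that $\g$ is classical. In type $A$, and for degenerate symbols in type $D$, all Lusztig subgroups are trivial.

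In general the Lusztig subgroup of an ideal depends only on its cell module. For a simple reflection $s$, the functor $\theta_s$ acts on Grothendieck groups as $1+s$, while $K(B_s)$ acts as $s-1$. So the cell modules of $\J$ and $\J^\vee$ differ by the sign character.

These modules are described in \cite[6.5, 6.6]{LO} by Temperley-Lieb patterns on the set $Z_1$ of single entries of a symbol. Tensoring with the sign character replaces each $z\in Z_1$ with $t-z$, for a fixed integer $t$, see \cite[4.5, 4.6]{Lu}. So it reflects the pattern.

In type $B$, the pattern with arcs $(z_1z_2),\ldots,(z_{2m-1}z_{2m})$ has trivial subgroup. Its reflection has arcs $(z_0z_1),\ldots,(z_{2m-2}z_{2m-1})$ and has trivial subgroup in type $C$. This settles types $B$ and $C$. In type $D$, the pattern $(z_1z_2),\ldots,(z_{2m-1}z_{2m})$ has trivial subgroup and is its own reflection. \qed

\subsection{Proof of Corollary \ref{Cor:ss} and examples}
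Let $T$ be the translation to the wall of a simple reflection $s$, and let $\theta_s$ be the corresponding wall-crossing functor for $\g$. By Theorem \ref{Thm:quiver}(3), the nonzero modules $TN_y$ are irreducible and pairwise non-isomorphic. Since
$$\Hom(\theta_sN_y,N_{y'})=\Hom(TN_y,TN_{y'}),$$
the module $\theta_sN_y$ is zero or has simple top $N_y$. So all its composition factors lie in the block of $N_y$.

Every indecomposable projective endofunctor is a summand of a product of the $\theta_s$, and every $\M_x$ is a quotient of some $\theta(\U_\rho)$. Hence the indecomposability of $\YCat_\dcell$ implies that $\Fin^\rho(\Walg)$ is a single block. By Theorem \ref{Thm:quiver}(1), the quiver is connected.

If $\Orb$ is neither zero nor principal, then $\dcell$ contains at least two left cells. So the quiver has an arrow. Then the quotient of $\Walg_\rho$ by $\I^2$ is not a semisimple bimodule, and the quotient of $\U_\rho$ by $\J_\dcell^2$ is not semisimple in $\HC_\Orb(\U_\rho)$. For $\Orb=\{0\}$ the category is semisimple by Weyl's theorem. For the principal orbit it is semisimple because $\Walg_\rho=\C$. \qed

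\begin{Ex}
Let $\lambda=\rho$.

(a) For $\Orb=\{0\}$ we have $\dcell=\{w_0\}$ and $E=H^\bullet(\mathcal B)$, and $\kappa:\h^*\to E^2$ is bijective. There are no arrows, and \eqref{eq:MC} says that $\h$ acts by zero. So $\Pi=\C$, in agreement with Weyl's theorem.

(b) For the principal orbit, $E=\C$ and $\Pi=S(\h)$.

(c) Let $\g$ be simple and $\Orb$ subregular. Then $a=1$ and $\mathcal D$ is the set of simple reflections. Formula \eqref{eq:class} gives
$$\bE^0_\dcell=\bE^2_\dcell=\be,\qquad \bE^1_\dcell=\bigoplus_{st\neq ts}\M_{st}.$$
If $\g$ is simply laced, the quiver is the double of the Dynkin diagram, with one relation at each vertex. The algebra $\Pi$ is then the deformed preprojective algebra of \cite{CBH}, taken over $S(\h)$.
\end{Ex}

\begin{thebibliography}{MMMTZ}

\bibitem[AS]{AS} M. Abouzaid, I. Smith. \emph{The symplectic arc algebra is formal}. Duke Math. J. 165 (2016).

\bibitem[BB]{BB} A. Beilinson, J. Bernstein. \emph{Localisation de $\g$-modules}. C. R. Acad. Sci. Paris 292 (1981).

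\bibitem[BeGi]{BeGi} A. Beilinson, V. Ginzburg. \emph{Wall-crossing functors and $\mathcal D$-modules}. Represent. Theory 3 (1999).

\bibitem[BG]{BG} J. Bernstein, S. Gelfand. \emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}. Compositio Math. 41 (1980).

\bibitem[BFO]{BFO} R. Bezrukavnikov, M. Finkelberg, V. Ostrik. \emph{Character D-modules via Drinfeld center of Harish-Chandra bimodules}. Invent. Math. 188 (2012).

\bibitem[BL]{BL} R. Bezrukavnikov, I. Losev. \emph{On dimension growth of modular irreducible representations of semisimple Lie algebras}. arXiv:1708.01385.

\bibitem[BM]{BM} R. Bezrukavnikov, I. Mirkovi\'c. \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}. Ann. of Math. 178 (2013).

\bibitem[BMR]{BMR} R. Bezrukavnikov, I. Mirkovi\'c, D. Rumynin. \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}. Ann. of Math. 167 (2008).

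\bibitem[BY]{BY} R. Bezrukavnikov, Z. Yun. \emph{On Koszul duality for Kac-Moody groups}. Represent. Theory 17 (2013).

\bibitem[BLPPW]{BLPPW} T. Braden, A. Licata, C. Phan, N. Proudfoot, B. Webster. \emph{Localization algebras and deformations of Koszul algebras}. Selecta Math. 17 (2011).

\bibitem[BLPW]{BLPW} T. Braden, A. Licata, N. Proudfoot, B. Webster. \emph{Quantizations of conical symplectic resolutions II: category $\mathcal O$ and symplectic duality}. Ast\'erisque 384 (2016).

\bibitem[BK]{BK} J. Brundan, A. Kleshchev. \emph{Representations of shifted Yangians and finite W-algebras}. Mem. Amer. Math. Soc. 196 (2008).

\bibitem[CBH]{CBH} W. Crawley-Boevey, M. Holland. \emph{Noncommutative deformations of Kleinian singularities}. Duke Math. J. 92 (1998).

\bibitem[DF]{DF} G. Dhillon, J. F{\ae}rgeman. \emph{Singular support for $G$-categories}. Preprint, 2023.

\bibitem[Do]{Do} C. Dodd. \emph{Injectivity of certain cycle maps for finite dimensional W-algebras}. Int. Math. Res. Not. (2014).

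\bibitem[GT]{GT} S. Goodwin, L. Topley. \emph{Modular finite W-algebras}. Int. Math. Res. Not. (2019).

\bibitem[L1]{L1} I. Losev. \emph{Finite-dimensional representations of W-algebras}. Duke Math. J. 159 (2011).

\bibitem[L2]{L2} I. Losev. \emph{On the structure of the category $\mathcal O$ for W-algebras}. S\'eminaires et Congr\`es 24.

\bibitem[L3]{L3} I. Losev. \emph{Dimensions of irreducible modules over W-algebras and Goldie ranks}. Invent. Math. 200 (2015).

\bibitem[LO]{LO} I. Losev, V. Ostrik. \emph{Classification of finite dimensional irreducible modules over W-algebras}. Compositio Math. 150 (2014).

\bibitem[Lu]{Lu} G. Lusztig. \emph{Characters of reductive groups over a finite field}. Ann. of Math. Studies 107, 1984.

\bibitem[MMMTZ]{MMMTZ} M. Mackaay, V. Mazorchuk, V. Miemietz, D. Tubbenhauer, X. Zhang. \emph{Simple transitive 2-representations of Soergel bimodules for finite Coxeter types}. Proc. London Math. Soc. 126 (2023).

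\bibitem[MM]{MM} V. Mazorchuk, V. Miemietz. \emph{Cell 2-representations of finitary 2-categories}. Compositio Math. 147 (2011).

\bibitem[MS]{MS} V. Mazorchuk, C. Stroppel. \emph{Categorification of (induced) cell modules and the rough structure of generalised Verma modules}. Adv. Math. 219 (2008).

\bibitem[Pe]{Pe} A. Petukhov. \emph{Finite-dimensional representations of minimal nilpotent W-algebras and zigzag algebras}. Represent. Theory 22 (2018).

\bibitem[P1]{P1} A. Premet. \emph{Irreducible representations of Lie algebras of reductive groups and the Kac-Weisfeiler conjecture}. Invent. Math. 121 (1995).

\bibitem[P2]{P2} A. Premet. \emph{Special transverse slices and their enveloping algebras}. Adv. Math. 170 (2002).

\bibitem[P3]{P3} A. Premet. \emph{Commutative quotients of finite W-algebras}. Adv. Math. 225 (2010).

\bibitem[S1]{S1} W. Soergel. \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}. J. Amer. Math. Soc. 3 (1990).

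\bibitem[S2]{S2} W. Soergel. \emph{The combinatorics of Harish-Chandra bimodules}. J. Reine Angew. Math. 429 (1992).

\bibitem[We]{We} B. Webster. \emph{Singular blocks of parabolic category $\mathcal O$ and finite W-algebras}. J. Pure Appl. Algebra 215 (2011).

\end{thebibliography}

\end{document}
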